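\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathrm{R}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Reali}{\mathcal{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Connectivity and dimension of semi-algebraic sets]
{Vanishing cycles and a linear exponent for connectivity and dimension of semi-algebraic sets}
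\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whether a semi-algebraic subset of $\R^k$ defined by $s$ polynomials of degree at most $d$ is empty can be decided with $(sd)^{O(k)}$ arithmetic operations. For counting the connected components of such a set, and for computing its dimension, the best general bounds have an exponent quadratic in $k$, and it has been a long-standing problem to make this exponent linear. We give deterministic algorithms of complexity $(sd)^{O(k)}$ for both problems. They work over every real closed field and require no smoothness, compactness or genericity. The result on components extends to projections of semi-algebraic sets, and includes deciding whether two points lie in the same component. Unlike earlier algorithms, ours do not recurse on the number of variables. They follow the complex critical values along one pencil of polynomials, and recover the real topology from the action of complex conjugation on vanishing cycles.
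\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{History and Background}
Basu and Zell \cite{BZ} sort the problems of algorithmic semi-algebraic geometry into logical ones (emptiness, truth of first order sentences) and topological ones (connected components, Betti numbers), and ask how their complexities compare. Their real analogue of Toda's theorem reduces the first group to the second, for compact sets and a fixed number of quantifier blocks. A polynomial time reduction in the opposite direction is not to be expected. For inputs with integer coefficients connectivity is $\mathbf{PSPACE}$-hard \cite{Reif}, whereas the recent preprint \cite{Meiburg} places sentences with a fixed number of blocks in the counting hierarchy.

One can still ask whether the two groups obey the same bound on running time. For the basic logical problem this bound is classical.

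\begin{theorem}[\cite{Renegar,BPR}]
\label{the:empty}
Emptiness of a semi-algebraic set defined by $s$ polynomials of degree at most $d$ in $k$ variables can be decided with $(sd)^{O(k)}$ arithmetic operations.
\end{theorem}

The basic topological problem is to count connected components, or to decide whether two points lie in the same one. The number of components is also bounded by $(sd)^{O(k)}$, but the algorithms have not reached this bound. The solution of Schwartz and Sharir \cite{SchS} is doubly exponential in $k$. Singly exponential algorithms were found by Canny \cite{Canny}, Grigoriev and Vorobjov \cite{GV92}, and Heintz, Roy and Solern\'o \cite{HRS}. For general semi-algebraic sets the best bound is $s^{k+1}d^{O(k^2)}$, due to Basu, Pollack and Roy \cite{BPR00}.

For algebraic sets, an idea of Safey El Din and Schost \cite{SS11} led to the bounds $d^{O(k\sqrt{k})}$ \cite{BRSS} and $(k^{\log k}d)^{O(k\log^2k)}$ \cite{BR}. If the set is moreover smooth and bounded, there is a probabilistic algorithm of complexity $(kd)^{O(k\log k)}$ \cite{SS17}. These algorithms construct a \emph{roadmap}, a curve that meets each component in a connected set. They do so by recursion on fibers of projections, and each level of the recursion contributes a factor $d^{O(k)}$.

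The computation of the dimension is in a similar state. For a set of dimension $k'$ the known bounds have the form $(sd)^{O(k'(k-k'))}$ \cite{Vorobjov,Koiran,BPRdim} (see also \cite{LS}), so that the exponent is again quadratic in the worst case. We refer to the survey \cite{Survey} for a discussion of both problems. In this paper we show that both can be solved within the bound of Theorem \ref{the:empty}.

\subsection{The model of computation}
\label{subsec:model}
Throughout, $\R$ is a real closed field, and connected means semi-algebraically connected. If $\R'$ is a real closed extension of $\R$, we write $\Ext(S)$ for the extension to $\R'$ of a semi-algebraic set $S$. Homology has coefficients in $\F$, and $b_i(S)=\dim\HH_i(S;\F)$.

\begin{notation}
Let $\PP\subset\R[X_1,\ldots,X_k]$ be finite. A \emph{$\PP$-semi-algebraic set} is given by a Boolean formula whose atoms prescribe the sign of an element of $\PP$. For $\sigma\in\{-1,0,1\}^{\PP}$ we denote by $\Reali(\sigma)$ the set of points at which each $P\in\PP$ has sign $\sigma(P)$. The connected components of the non-empty sets $\Reali(\sigma)$ are the \emph{cells} of $\PP$. Degree bounds $d$ are always at least $2$.
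\end{notation}

Our algorithms run on a Blum-Shub-Smale machine over $\R$. They draw no advantage from repeated squaring, and it is convenient to build this into the measure of complexity.

\begin{definition}
\label{def:cost}
An algorithm has \emph{cost} at most $M$ if it performs at most $M$ ring operations, sign tests and bit operations, and if every element of $\R$ that it computes is given by a polynomial of degree at most $M$ in the input, with rational coefficients.
\end{definition}

The Boolean formula defining the input set is used only to test whether a given $\sigma$ satisfies it. We make $(sd)^{O(k)}$ such tests and, as usual, leave them out of the cost.

We use the following standard tools from \cite[Chapters 8 and 10--13]{BPR}. The quantities they compute are obtained by a bounded number of rounds of forming determinants, which can be evaluated without division.

\begin{enumerate}
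\item[(A)] The determinant of an $N\times N$ matrix, whose entries are polynomials of degree at most $N$ in a bounded number of variables, can be computed at cost $N^{O(1)}$.
\item[(B)] Consider first order formulas of length at most $N$, involving polynomials of degree at most $N$ in a \emph{bounded} number of variables. Using cylindrical decomposition one can, at cost $N^{O(1)}$, eliminate quantifiers, describe the connected components of the set defined, sort the real roots of univariate polynomials, and evaluate signs at these roots.
\item[(C)] For $s$ polynomials of degree at most $d$ in $k$ variables one can compute, at cost $(sd)^{O(k)}$, a finite set of \emph{sample points} meeting every cell, together with the signs of the polynomials at these points. The coordinates of each point are given as rational functions of one real root of a univariate polynomial, all degrees being $d^{O(k)}$.
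\end{enumerate}

\begin{remark}
\label{rem:extensions}
Let $\theta$ be an infinitely large or infinitely small positive element over $\R$, or a specified real root of a polynomial of degree at most $M$. An algorithm of cost $M$ can be run at cost $M^{O(1)}$ on inputs that are polynomials of degree at most $M$ in $\theta$. Indeed, one computes with $\theta$ as an indeterminate, and evaluates signs by inspecting an extreme coefficient or by (B). The same holds for a bounded number of successive adjunctions. The number of elements we adjoin at any one time will be bounded by an absolute constant.
\end{remark}

\subsection{Statements of the main theorems}
In the following statements $\PP\subset\R[X_1,\ldots,X_k]$ consists of $s$ polynomials of degree at most $d$, and $S\subset\R^k$ is an arbitrary $\PP$-semi-algebraic set.

\begin{theorem}[Connectivity]
\label{the:main}
There is a deterministic algorithm of cost $(sd)^{O(k)}$ which computes the number of connected components of $S$, outputs exactly one point in each of them, and decides whether two given points of $S$ lie in the same component.

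The same holds, with the same bound, for the image $\pi(S)$ under a coordinate projection $\pi:\R^k\to\R^\ell$.
\end{theorem}

\begin{theorem}[Dimension]
\label{the:main2}
There is a deterministic algorithm of cost $(sd)^{O(k)}$ which computes the dimension of $S$.
\end{theorem}

The proof also has a consequence that does not mention algorithms.

\begin{corollary}
\label{cor:degree}
Every connected component of $S$ can be defined by a quantifier-free formula whose polynomials have degree $(sd)^{O(k)}$.
\end{corollary}

For an algebraic set we may take $s=1$, and the degree is then $d^{O(k)}$. The descriptions obtained from roadmaps in \cite[Chapter 16]{BPR} have degree $d^{O(k^3)}$.

\begin{remark}
The exponent in Theorem \ref{the:main} is optimal up to a constant factor. If each polynomial is a product of $d$ factors $X_i-a$, the set where none of them vanishes can have more than $(\lfloor s/k\rfloor d)^k$ components, and the algorithm has to output a point in each.
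\end{remark}

\begin{remark}
The results have three limitations. The algorithm decides that two points can be joined without producing a path, so we do not obtain a roadmap of complexity $(sd)^{O(k)}$. The exponent of $s$ is $O(k)$, and not $k+1$ as in \cite{BPR00}. Finally, the homology computed along the way has coefficients in $\F$. This suffices for components and dimension, but does not give the Poincar\'e polynomial of \cite{BZ}, which is formed from the ranks of the integral homology groups.
\end{remark}

\subsection{Summary of the main ideas}
Both theorems are reduced to questions about the sublevel sets $\{g\le c\}\subset\RR^n$ of one polynomial
\[
g=X_1^D+\cdots+X_n^D+(\text{terms of lower degree}),
\]
where $n\le k+2$ and $D=O(sd)$. The critical points of $g$ and their indices are easy to find. The difficulty is to tell whether passing a critical point creates a homology class or kills one. For instance, a saddle may join two components or close a loop. A roadmap algorithm settles this by constructing paths. We settle it by linear algebra, in two steps.

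\subsubsection{From complex to real}
Each of the $(D-1)^n$ complex critical points of $g$ has a vanishing cycle. The intersection numbers of these cycles determine how complex conjugation $J$ acts on them. We apply Smith theory to the preimage of a thin neighborhood of a real interval, relative to one fiber. This pair has homology in a single degree, and for that reason the usual inequality becomes an exact formula. If $j$ real critical values lie below $c$, then
\[
\sum_i b_i(\{g\le c\})=j-2\rho_j,
\]
where $\rho_j$ is the rank of $1+J$ on the span of their vanishing cycles. So the $j$-th real critical point kills a class exactly when $\rho_j>\rho_{j-1}$.

\subsubsection{Computing the intersection numbers}
For a sum of univariate polynomials the intersection matrix is known explicitly. We join such a sum to $g$ by an arc in a complex pencil. Along the arc the critical values move in the plane, and the matrix changes only when one of them passes another in height. It then changes by an elementary row and column operation. The motion is described by a curve of degree $D^{O(n)}$ in three real variables, which can be analyzed in time polynomial in its degree. This is done once, and so the exponent is linear.

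\subsubsection{Sources of the method}
The topological tools are classical. Picard--Lefschetz theory and the transformations of distinguished bases are presented in \cite{AGV}, and the initial matrix comes from a theorem of Gabrielov \cite{Gabrielov}. The link between real critical points and intersection matrices goes back to A'Campo \cite{ACampo} and Gusein-Zade \cite{GZ}. The closest earlier work is Vassiliev's enumeration of real morsifications of singularities \cite{Vassiliev}, which updates intersection matrices as critical values move and uses the action of conjugation on vanishing cycles. Smith theory is a standard tool of real algebraic geometry \cite{DK}. Picard--Lefschetz theory has been used to compute the homology of complex hypersurfaces in \cite{LPV}.

On the algebraic side, perturbation by a sum of high powers is the usual device of the critical point method \cite{BPR}. Our treatment of projections uses a thickened form of the fiber products in \cite{GVZ,BZ}, with two scales of infinitesimals as in \cite{GV09}.

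\medskip
Section \ref{sec:top} contains the topology, over the real and complex numbers. Section \ref{sec:constr} turns it into algorithms over an arbitrary real closed field. The main theorems are proved in Section \ref{sec:proof}.

\section{Topological Ingredients}
\label{sec:top}

\begin{notation}
Fix $n\ge2$ and an even integer $D\ge4$, and put $\mu=(D-1)^n$. Let $f=X_1^D+\cdots+X_n^D$, and let $\mathcal A$ be the affine space of complex polynomials $g$ with $\deg(g-f)<D$. Every $g\in\mathcal A$ has $\mu$ critical points counted with multiplicity (see Section \ref{subsec:charpoly}). We call $g$ a \emph{Morse polynomial} if it has $\mu$ distinct critical values. All its critical points are then non-degenerate.
\end{notation}

\subsection{Vanishing cycles}
We first place ourselves in the setting of local singularity theory. Let $B$ be the closed unit ball of $\CC^n$, and let
\[
\Delta=\{u\in\CC\mid |\re u|\le r,\ |\im u|\le r\}.
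\]
Choose $r>0$ so small that the fibers of $f$ over $\Delta$ are transversal to $\partial B$, and that $f>2r$ on $\RR^n\cap\partial B$. If $g\in\mathcal A$ is close enough to $f$, then its fibers over $\Delta$ are transversal to $\partial B$, its critical points are interior to $B$, and its critical values have modulus less than $r/2$. If $g$ is also real, then $g>r$ on $\RR^n\setminus B$.

For large $\lambda>0$ the substitution $g\mapsto\lambda^{-D}g(\lambda X)$ brings any given compact subset of $\mathcal A$ this close to $f$. It multiplies all critical values by the same positive number, and it rescales the real sublevel sets. It therefore affects none of our statements, and we perform it tacitly.

For a Morse polynomial $g$, let $F=g^{-1}(-r)\cap B$, and let $\langle\cdot,\cdot\rangle$ be the intersection form on $\HH_{n-1}(F)$. It is symmetric, since the coefficients are in $\F$. A path in $\Delta$ from a critical value to $-r$, which meets no further critical value, determines a \emph{vanishing cycle} in $\HH_{n-1}(F)$. A system of such paths, one for each critical value, is \emph{distinguished} if the paths are simple and meet only at $-r$.

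\begin{theorem}[Picard--Lefschetz theory]
\label{the:PL}
Let $(\delta_u)$ be the vanishing cycles of a distinguished system, indexed by the critical values $u$.
\begin{enumerate}
\item The $\delta_u$ form a basis of $\HH_{n-1}(F)$, and $\langle\delta_u,\delta_u\rangle=0$.
\item The monodromy of the loop which runs along the path of $u$, goes once around $u$ in either direction, and returns, is
\[
T_u(a)=a+\langle a,\delta_u\rangle\delta_u .
\]
\item Let $\Sigma\subset\Delta$ be a closed rectangle whose boundary contains $-r$ and no critical value. Suppose that $\Sigma$ contains the paths of all critical values lying in it, and put $Y=g^{-1}(\Sigma)\cap B$. Then $\HH_q(Y,F)=0$ for $q\ne n$, and the boundary homomorphism maps $\HH_n(Y,F)$ isomorphically onto the span of the $\delta_u$ with $u\in\Sigma$.
\item If $g$ varies continuously among Morse polynomials, and the distinguished system varies continuously with it, then the $\delta_u$ and the intersection form are preserved by parallel transport.
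\end{enumerate}
\end{theorem}

\begin{proof}
These are the reductions modulo $2$ of standard facts, see \cite[Chapters 1 and 2]{AGV}. In (3), the group $\HH_n(Y,F)$ has as a basis the thimbles over the paths in $\Sigma$ (see also \cite[\S5]{Lamotke}). Their boundaries are the $\delta_u$, which are independent by (1).
\end{proof}

We now single out one system of paths.

\begin{definition}
Order the critical values by imaginary part, breaking ties by real part, and denote this order by $\prec$. For all small $\kappa>0$ the function $\im u+\kappa\re u$ is injective on the critical values and induces $\prec$. The \emph{standard path} of $u$ leaves $u$ in the direction $-1+\mathrm{i}\kappa$, continues to the left side of $\Delta$, and follows that side to $-r$.

After their final portions are slightly separated, these paths form a distinguished system, whose isotopy class does not depend on the small number $\kappa$. Its vanishing cycles are the \emph{standard basis}, and the matrix $(\langle\delta_u,\delta_v\rangle)$ is the \emph{intersection matrix} of $g$.
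\end{definition}

\subsection{Moving the critical values}
Let $g_\tau$, $0\le\tau\le1$, be a continuous family of Morse polynomials. Its critical values are $\mu$ continuous functions $u_\alpha(\tau)$. At each time, $\prec$ gives an order on the labels $\alpha$. We identify the homology groups of the fibers $F$ at different times by parallel transport.

\begin{lemma}
\label{lem:move}
Let $I\subset[0,1]$ be an open interval on which all the functions $\im(u_\alpha-u_\beta)$ have constant sign in $\{-1,0,1\}$, and let $\tau_0$ be an endpoint of $I$.
\begin{enumerate}
\item The order and the standard basis are constant on $I$.
\item Pass from the order on $I$ to the order at $\tau_0$, or the other way, by a shortest sequence of transpositions of adjacent labels. Two labels that are transposed have critical values with different real parts at $\tau_0$. Whenever $\alpha,\beta$ are transposed and $\re u_\alpha(\tau_0)<\re u_\beta(\tau_0)$, make the replacement
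\begin{equation}
\label{eq:move}
\delta_\beta\ \longleftarrow\ \delta_\beta+\langle\delta_\beta,\delta_\alpha\rangle\delta_\alpha .
\end{equation}
These replacements transform the one standard basis into the other.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\im(u_\alpha-u_\beta)$ vanishes on $I$, then $\re(u_\alpha-u_\beta)$ has no zero there. So the order is constant on $I$, and on each compact subinterval a single value of $\kappa$ can be used. Theorem \ref{the:PL}(4) gives (1).

A shortest sequence transposes only pairs on which the two orders disagree. By continuity, the critical values of such a pair have equal imaginary parts at $\tau_0$, and hence different real parts.

A vanishing cycle depends only on the homotopy class of its path. In comparing two systems of paths we are therefore free to move the critical values, together with the paths, by an isotopy of $\Delta$. Surround the points $u_\alpha(\tau_0)$ by small squares of equal size, centered at these points and with sides parallel to the axes. Take them so small that, whenever two centers have different imaginary (respectively real) parts, the projections of their squares to the imaginary (respectively real) axis are disjoint. Let $\mathcal U$ be the set of configurations with one point in each square. It is convex, so transport of paths within $\mathcal U$ does not depend on the route. It contains the configuration at a time $\tau\in I$ close to $\tau_0$, and those at all times in between.

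Apply to the configurations at $\tau$ and at $\tau_0$ a shear $u\mapsto u+\mathrm{i}\kappa\re u$ with very small $\kappa>0$. We obtain two configurations in $\mathcal U$ with pairwise distinct heights, arranged in the two given orders. The standard paths become horizontal rays pointing to the left. Within $\mathcal U$ we can move from one configuration to the other so that heights are exchanged one adjacent pair at a time, following the chosen sequence. This is possible because the squares of a transposed pair have the same vertical extent, and because two configurations with the same order of heights are joined by a segment along which no exchange occurs.

Between exchanges the horizontal rays move by an isotopy. At the exchange of $\alpha$ and $\beta$, the point on the left, $u_\alpha$, crosses the ray of $u_\beta$, and no other ray is crossed. The new path of $u_\beta$ thus differs from the old one by a loop around $u_\alpha$ along the path of $u_\alpha$. Theorem \ref{the:PL}(2) gives \eqref{eq:move}.
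\end{proof}

In terms of the intersection matrix, \eqref{eq:move} does nothing if the entry $(\alpha,\beta)$ is $0$. Otherwise it adds row $\alpha$ to row $\beta$, and then column $\alpha$ to column $\beta$.

\subsection{A polynomial with known intersection matrix}
Let
\[
p(X)=\prod_{j=1}^D(X-2^j).
\]
For $1\le j\le D-1$ it has one critical point $\xi_j\in(2^j,2^{j+1})$, and the critical value $v_j=p(\xi_j)$ has sign $(-1)^j$. The identity
\[
p(2X)=2^D\,\frac{X-1}{X-2^D}\,p(X)
\]
shows that $|v_{j+1}|\ge|p(2\xi_j)|>|v_j|$, so the $v_j$ are distinct. By root isolation we find, in time $D^{O(1)}$, a power $\eta$ of $1/2$ such that
\[
4\eta^D\max_j|v_j|<\min_{j\ne l}|v_j-v_l|.
\]

\begin{notation}
We put
\[
h=\sum_{i=1}^n\eta^{D(i-1)}\,p(X_i/\eta^{i-1})\ \in\ \mathcal A .
\]
Its critical values are the real numbers $\sum_i\eta^{D(i-1)}v_{\alpha_i}$, for $\alpha\in\{1,\ldots,D-1\}^n$. By the choice of $\eta$ they are distinct, and they are ordered as the vectors $(v_{\alpha_1},\ldots,v_{\alpha_n})$ are ordered lexicographically. In particular $h$ is a Morse polynomial.

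Let $L$ be the $(D-1)\times(D-1)$ matrix over $\F$ in which $L_{jl}=1$ if and only if $j=l$, or $j$ is odd and $|j-l|=1$.
\end{notation}

\begin{lemma}
\label{lem:start}
With rows and columns indexed by the labels $\alpha$, the intersection matrix of $h$ is $L^{\otimes n}+(L^{\otimes n})^{t}$.
\end{lemma}

\begin{proof}
When all critical values are real, any paths through the open upper half-plane give the standard basis.

Consider first the polynomial $p$, using reduced homology. The preimage of the open upper half-plane consists of $D$ sheets, and the closure of each contains exactly one root of $p$. Number the sheets accordingly. The real interval of monotonicity containing $2^j$ lies in the boundary of the $j$-th sheet. Hence the sheets which meet at $\xi_j$ are those numbered $j$ and $j+1$, and $\delta_j$ is the sum of the two corresponding points of the fiber. It follows that $\langle\delta_j,\delta_l\rangle=1$ exactly when $|j-l|=1$. So the intersection matrix of $p$ is $L+L^t$. Moreover, $L$ is upper unitriangular when the indices are listed by increasing critical value.

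We now use Gabrielov's theorem (\cite{Gabrielov}, \cite[\S2.7]{AGV}). Let $f_1,f_2$ be morsifications of isolated singularities in separate variables, each with a distinguished system of paths. Suppose that the critical values and paths of $f_2$ are very small compared to the distances between the critical values of $f_1$. Then $f_1+f_2$ has a distinguished system, ordered lexicographically, whose $(j,l)$-th path follows the $l$-th path of $f_2$, translated to the $j$-th critical value of $f_1$, and then the $j$-th path of $f_1$. If the intersection matrices modulo $2$ of the summands are $L_i+L_i^t$, with $L_i$ upper unitriangular, then that of the sum is $L_1\otimes L_2+(L_1\otimes L_2)^t$. Reversing the numbering of both systems does not change this matrix.

Decreasing $\eta$ keeps the critical values of $h$ real and distinct, and so does not change its intersection matrix. We may therefore apply the theorem $n-1$ times. All the paths it produces run in the upper half-plane, and the lemma follows.
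\end{proof}

\subsection{Complex conjugation and Smith theory}
Let $g\in\mathcal A$ be a Morse polynomial with real coefficients. A critical point with a real critical value is real, since otherwise it would share this value with its conjugate.

\begin{notation}
\label{not:real}
Let $c_1<\cdots<c_m$ be the real critical values of $g$. Let $x_j\in\RR^n$ be the critical point with value $c_j$, and $\iota_j$ its Morse index. Let $\delta_j$ be the element of the standard basis belonging to $c_j$, and $T_j$ the corresponding map from Theorem \ref{the:PL}(2). Complex conjugation preserves $F$, and we denote by $J$ both conjugation and its action on homology. Finally, $V_j$ is the span of $\delta_1,\ldots,\delta_j$.
\end{notation}

\begin{lemma}
\label{lem:conj}
For every $j$ we have $J\delta_j=T_1T_2\cdots T_{j-1}\delta_j$. In particular $V_j$ is invariant under $J$.
\end{lemma}

\begin{proof}
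For small $\kappa$, the standard paths of $c_1,\ldots,c_m$ and their conjugates lie in a horizontal strip containing no non-real critical value. For $1\le l\le j$, let $\gamma_l$ be the path from $c_j$ to $-r$ in this strip which passes below $c_{j-1},\ldots,c_l$ and above $c_{l-1},\ldots,c_1$. Then $\gamma_j$ is the standard path, and $\gamma_1$ is its conjugate, whose vanishing cycle is $J\delta_j$. The paths $\gamma_l$ and $\gamma_{l+1}$ differ by a loop around $c_l$ along the standard path of $c_l$. So the vanishing cycle of $\gamma_l$ is the image under $T_l$ of that of $\gamma_{l+1}$.
\end{proof}

We denote by $\rho_j$ the rank of $1+J$ on $V_j$, with $\rho_0=0$. By Lemma \ref{lem:conj}, these ranks are determined by the intersection matrix.

\begin{proposition}
\label{prop:smith}
If $c\in\RR$ is a regular value of $g$ with exactly $j$ real critical values below it, and $X=\{x\in\RR^n\mid g(x)\le c\}$, then
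\[
\sum_i b_i(X)=j-2\rho_j .
\]
\end{proposition}

\begin{proof}
On $\RR^n$ the function $g$ is proper and bounded below. For $j=0$ the set $X$ is empty. For $j>0$ its homotopy type depends only on $j$, so we may assume $|c|<r$. Let
\[
\Sigma=\{u\mid -r\le\re u\le c,\ |\im u|\le w\},\qquad Y=g^{-1}(\Sigma)\cap B,
\]
where $w>0$ is so small that $\Sigma$ contains no non-real critical value. The group $G=\{1,J\}$ acts on the pair $(Y,F)$. The minimum of $g$ on $\RR^n$ is $c_1>-r$, and $g>r$ on $\RR^n\setminus B$. Hence the fixed set of $Y$ is $X$, and it is disjoint from $F$. Triangulating the compact semi-algebraic set $Y/G$ and lifting, we get an invariant triangulation of $Y$ in which $X$ and $F$ are subcomplexes.

We compute the Borel equivariant cohomology $\HH^q_G(Y,F)$, for $q>2n$, in two ways (see \cite[Chapter VII]{Bredon}). By Theorem \ref{the:PL}(3), the cohomology of $(Y,F)$ is concentrated in degree $n$. There it is the $G$-module $V_j^*$, because the boundary homomorphism commutes with $J$. The spectral sequence of the Borel construction thus has one row, and
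\[
\HH^q_G(Y,F)\cong\HH^{q-n}(G;V_j^*)=\ker(1+J^*)/\operatorname{im}(1+J^*).
\]
This space has dimension $j-2\rho_j$.

On the other hand, $G$ acts freely outside $X$. So $\HH^*_G(Y,X\cup F)$ is the cohomology of the quotient pair, which vanishes in degrees above $\dim Y=2n$. The exact sequence of the triple $(Y,X\cup F,F)$ gives
\[
\HH^q_G(Y,F)\cong\HH^q_G(X\cup F,F)=\HH^q(X\times BG)\cong\bigoplus_i\HH^i(X).
\]
Comparing dimensions proves the proposition.
\end{proof}

Morse theory now separates the degrees, and also the components. Put
\begin{equation}
\label{eq:ej}
e_j=1-2(\rho_j-\rho_{j-1}),\qquad 1\le j\le m.
\end{equation}

\begin{theorem}
\label{the:betti}
Let $c\in\RR$ be a regular value of $g$, and let $\Omega$ be a union of connected components of $\{x\in\RR^n\mid g(x)\le c\}$. Then for all $i$,
\begin{equation}
\label{eq:betti}
\begin{split}
b_i(\Omega)={}&\card\{j\mid x_j\in\Omega,\ e_j=1,\ \iota_j=i\}\\
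&-\card\{j\mid x_j\in\Omega,\ e_j=-1,\ \iota_j=i+1\}.
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
Let $a$ increase from $-\infty$ to $c$. The set $\{g\le a\}$ is the disjoint union of two open and closed parts, the one inside $\Omega$ and the one outside. Their homology changes only when $a$ passes some $c_j$. Then a cell of dimension $\iota_j$ is attached to the part containing $x_j$, and the homology of the other part is unchanged. Attaching this cell either raises $b_{\iota_j}$ by one or lowers $b_{\iota_j-1}$ by one. By Proposition \ref{prop:smith} the sum of the Betti numbers changes by $e_j$, so the first case occurs when $e_j=1$ and the second when $e_j=-1$.
\end{proof}

\begin{example}
The mechanism is already visible in one variable. A quartic with two minima and one maximum has $\langle\delta_1,\delta_2\rangle=0$ and $\langle\delta_1,\delta_3\rangle=\langle\delta_2,\delta_3\rangle=1$. Conjugation fixes $\delta_1$ and $\delta_2$, and sends $\delta_3$ to $\delta_1+\delta_2+\delta_3$. Thus $(e_1,e_2,e_3)=(1,1,-1)$, which expresses that two components are created and then joined.
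\end{example}

\section{Semi-algebraic Constructions}
\label{sec:constr}

We return to an arbitrary real closed field $\R$. Complex now means over $\R[\mathrm{i}]$. We write $N=D^n$.

\subsection{The polynomial of critical values}
\label{subsec:charpoly}
For $g\in\mathcal A$, the derivative $\partial g/\partial X_i$ equals $DX_i^{D-1}$ plus terms of lower degree. These $n$ polynomials have pairwise coprime leading monomials, so they form a Gr\"obner basis. The quotient algebra has as a basis the $\mu$ monomials with all exponents at most $D-2$. Let $M_q$ be the matrix of multiplication by a polynomial $q$ in this basis, and put
\[
\chi_g(U)=\det(U\cdot\mathrm{Id}-M_g).
\]
By Stickelberger's theorem \cite[Chapter 4]{BPR}, the eigenvalues of $M_q$ are the values of $q$ at the critical points of $g$, counted with multiplicity. Thus $g$ is a Morse polynomial if and only if $\chi_g$ is square-free. In that case the critical point with value $u$ has $i$-th coordinate
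\begin{equation}
\label{eq:rur}
-\frac{1}{\chi_g'(u)}\,\frac{\partial}{\partial z}\Big|_{z=0}\det(u\cdot\mathrm{Id}-M_g-zM_{X_i}).
\end{equation}

\begin{lemma}
\label{lem:charpoly}
Given $g\in\mathcal A$, the polynomial $\chi_{h+t(g-h)}(U)$ in the variables $t,U$, and the rational functions \eqref{eq:rur}, can be computed at cost $N^{O(1)}$. Their degrees are $N^{O(1)}$.
\end{lemma}

\begin{proof}
We need the normal forms of the monomials of degree at most $nD$. There are $\binom{nD+n}{n}=N^{O(1)}$ of them. One reduction step expresses a monomial outside the basis through monomials of lower degree, so the normal forms can be tabulated in order of increasing degree. Their coefficients are polynomials of degree at most $nD$ in the coefficients of the input. Now apply (A).
\end{proof}

\subsection{Classifying the real critical points}
The next proposition is the algorithmic core of the paper.

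\begin{proposition}
\label{prop:core}
Given a Morse polynomial $g\in\mathcal A$ with coefficients in $\R$, one can compute at cost $N^{O(1)}$ its critical points $x_j\in\R^n$, their indices $\iota_j$, and signs $e_j$, such that \eqref{eq:betti} holds for every regular value $c$ and every union $\Omega$ of connected components of $\{g\le c\}$.
\end{proposition}

\begin{proof}
The algorithm has five steps.

\emph{Step 1: an arc of Morse polynomials.}
Compute $\chi(t,U)=\chi_{h+t(g-h)}(U)$ and its discriminant $E(t)$ with respect to $U$. Since $h$ and $g$ are Morse polynomials, $E(0)E(1)\ne0$. For $\nu=0,1,\ldots,\deg E$ consider the arc
\[
t_\nu(\tau)=\tau+\mathrm{i}\,\nu\,\tau(1-\tau),\qquad 0\le\tau\le1 .
\]
These arcs have only their endpoints in common, so one of them contains no root of $E$. Find one by (B), and put $g_\tau=h+t_\nu(\tau)(g-h)$. Every $g_\tau$ is a Morse polynomial.

\emph{Step 2: the motion of the critical values.}
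The set
\[
\Gamma=\{(\tau,a,b)\in[0,1]\times\R^2\mid\chi(t_\nu(\tau),a+\mathrm{i}b)=0\}
\]
is given by two real equations of degree $N^{O(1)}$ in three variables. Its connected components are the graphs of the $\mu$ critical values $u_\alpha(\tau)$. Compute descriptions of these components by (B). Label them by $\alpha\in\{1,\ldots,D-1\}^n$, using the known order of the critical values of $h$.

For each pair $\alpha,\beta$, the set of $\tau$ at which $\im(u_\alpha-u_\beta)$, or $\re(u_\alpha-u_\beta)$, has a prescribed sign is defined by a formula in five variables. Eliminate the quantifiers and sort all the endpoints obtained. This gives a subdivision of $[0,1]$ into $N^{O(1)}$ points and open intervals on which all these signs are constant, together with the signs themselves. Determine also which of the values $u_\alpha(1)$ are real.

\emph{Step 3: the intersection matrix.}
Start with the matrix of Lemma \ref{lem:start} and traverse the subdivision. At each passage from a point to an interval, or from an interval to a point, apply Lemma \ref{lem:move}. Each passage takes at most $\mu^2$ row and column operations over $\F$.

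\emph{Step 4: the signs.}
Restrict the final matrix to the labels with $u_\alpha(1)$ real, listed by increasing value. Compute $J$ by Lemma \ref{lem:conj}, the ranks $\rho_j$ by Gaussian elimination over $\F$, and the $e_j$ by \eqref{eq:ej}.

\emph{Step 5: the points and their indices.}
The point $x_j$ is given by \eqref{eq:rur}, evaluated at the $j$-th real root of $\chi_g$. The characteristic polynomial of the Hessian at $x_j$ has only real roots. By Descartes' rule, $\iota_j$ is therefore determined by the signs of its coefficients, which are found by (A) and (B).

The algorithm makes $N^{O(1)}$ calls to (A) and (B), on data of size $N^{O(1)}$, and these calls are composed only to a bounded depth. So its cost is $N^{O(1)}$.

For $\R=\RR$, Lemmas \ref{lem:start} and \ref{lem:move} show that Step 3 ends with the intersection matrix of $g$. Correctness then follows from Theorem \ref{the:betti}.

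For the general case fix $n$ and $D$. The algorithm is then a finite tree of sign tests on rational polynomials in the coefficients of $g$. Apply Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR}, over the real algebraic numbers, to the family of sets $\{g\le c\}$ with the critical points marked. The space of pairs $(g,c)$ splits into finitely many semi-algebraic pieces. On each piece the components, their Betti numbers, and the distribution of the critical points among them are constant, and they remain the same over every real closed field. Thus the validity of \eqref{eq:betti} for all inputs is a first order sentence. It holds over $\RR$, and hence over $\R$ by the Tarski--Seidenberg principle.
\end{proof}

\subsection{Algebraic sets}
We next replace an algebraic set, possibly singular and unbounded, by a sublevel set of a Morse polynomial.

\begin{lemma}
\label{lem:tube}
Let $Q$ be a polynomial which is non-negative on $\R^n$, with zero set $Z$. Let $P_1,\ldots,P_s$ be polynomials without zeros on $Z$, and put $O=\{P_1>0,\ldots,P_s>0\}$. For all sufficiently large $c$, and all $T$ sufficiently large depending on $c$, the $P_i$ have no zeros on
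\[
X=\{x\in\R^n\mid h(x)+TQ(x)\le c\},
\]
and $X\cap O$ is homotopy equivalent to $Z\cap O$.
\end{lemma}

\begin{proof}
By Hardt's theorem applied to $h|_Z$, the set $Z_c=Z\cap\{h\le c\}$ is a deformation retract of $Z$ for large $c$. Fix such a $c$, and for $a>0$ consider the closed and bounded set
\[
\mathcal X_a=\{(x,t)\mid 0\le t\le a,\ h(x)\le c,\ Q(x)\le t\,(c-h(x))\}.
\]
Its fiber over $t=0$ is $Z_c$, and its fiber over $t=1/T$ is $X$.

A continuous semi-algebraic function on a closed and bounded set can be triangulated \cite[Theorem 4.5]{Coste}. Applying this to the function $t$, we see that $\mathcal X_a$ deformation retracts to $Z_c\times\{0\}$ for small $a$. For small $a$ the $P_i$ also have no zeros on $\mathcal X_a$, since they have none on the fiber over $0$. The fibers increase with $t$, so raising $t$ to $a$ is a deformation retraction of $\mathcal X_a$ to its fiber over $a$. Take $a=1/T$. All these deformations take place in sets where no $P_i$ vanishes, so they preserve the part lying over $O$.
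\end{proof}

\begin{proposition}
\label{prop:algebraic}
In the situation of Lemma \ref{lem:tube}, suppose that $Q$ and the $P_i$ have degree at most $d$. Then the numbers $b_i(Z\cap O)$ can be computed at cost $(s+1)\,d^{O(n)}$.
\end{proposition}

\begin{proof}
Let $D$ be the least even integer greater than $d$. Adjoin to $\R$ an infinitely large element $c$, and then an element $T$ infinitely large over $\R(c)$, and pass to the real closure. Put $g=h+TQ$.

The discriminant of $\chi_{h+tQ}(U)$ is a polynomial in $t$ which does not vanish at $0$. As $T$ is transcendental over $\R$, it follows that $g$ is a Morse polynomial. As $c$ and $T$ are algebraically independent over $\R$, we also have $\chi_g(c)\neq0$, so $c$ is a regular value.

By Hardt's theorem, the conclusion of Lemma \ref{lem:tube} on zeros and Betti numbers is a semi-algebraic condition on $(c,T)$. It therefore holds for our infinitely large values. Thus $\Omega=\{g\le c\}\cap\Ext(O)$ is a union of components of $\{g\le c\}$, and $b_i(\Omega)=b_i(Z\cap O)$.

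Apply Proposition \ref{prop:core} to $g$. Decide which of the points $x_j$ belong to $\Omega$ by evaluating the signs of $g-c$ and of the $P_i$ at them, and use \eqref{eq:betti}. The bound on the cost follows from Remark \ref{rem:extensions}.
\end{proof}

\subsection{Deciding whether two points lie in the same cell}
Let $\PP$ consist of $s$ polynomials of degree at most $d$ in $k$ variables. To pass from inequalities to equations we use a single new variable.

\begin{notation}
\label{not:sigma}
For $\sigma\in\{-1,0,1\}^{\PP}$ put
\[
G_\sigma=\prod_{\sigma(P)\ne0}P,\qquad
Q_\sigma=\sum_{\sigma(P)=0}P^2+(X_{k+1}G_\sigma-1)^2,
\]
and let $Z_\sigma\subset\R^{k+1}$ be the zero set of $Q_\sigma$. The degree of $Q_\sigma$ is at most $2sd+2$. The polynomials $\sigma(P)P$ with $\sigma(P)\ne0$ have no zeros on $Z_\sigma$. The map $x\mapsto(x,1/G_\sigma(x))$ is a homeomorphism from $\Reali(\sigma)$ onto the open and closed part of $Z_\sigma$ on which all of them are positive.
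\end{notation}

\begin{proposition}
\label{prop:cell}
Given $\PP$ and two points of $\R^k$, one can decide at cost $(sd)^{O(k)}$ whether they lie in the same cell of $\PP$.
\end{proposition}

\begin{proof}
We may assume that the points are distinct and satisfy the same sign condition $\sigma$. Let $a,b\in Z_\sigma$ be their images. We have to decide whether $a$ and $b$ lie in the same component of $Z_\sigma$.

Write $\mathbf X=(X_1,\ldots,X_{k+1})$, let $W$ be a further variable, and put
\begin{align*}
C={}&|\mathbf X-a|^2|b-a|^2-\bigl((\mathbf X-a)\cdot(b-a)\bigr)^2\\
&+\bigl((\mathbf X-a)\cdot(\mathbf X-b)+W^2\bigr)^2 .
\end{align*}
By the Cauchy--Schwarz inequality, the first line is non-negative and vanishes exactly when $\mathbf X$ is on the line through $a$ and $b$. So $C\ge0$, and its zero set is a circle which meets the hyperplane $W=0$ exactly in $(a,0)$ and $(b,0)$.

The zero set $Z'$ of the non-negative polynomial $(Q_\sigma+W^2)\,C$ is the union of $Z_\sigma\times\{0\}$ with this circle. Hence $b_0(Z')=b_0(Z_\sigma)$ if $a$ and $b$ lie in the same component of $Z_\sigma$, and $b_0(Z')=b_0(Z_\sigma)-1$ otherwise. Denominators in the coordinates of $a$ and $b$ are removed by multiplying $C$ by an even power of them. We compute both numbers by Proposition \ref{prop:algebraic}, with at most $k+2$ variables and degree $O(sd)$.
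\end{proof}

By Remark \ref{rem:extensions}, the same bound holds when the two points are given in the form produced by (C).

\section{Proof of the main theorems}
\label{sec:proof}

For Theorem \ref{the:main} it remains to find out how the cells fit together. We treat $\pi(S)$ from the start, the case of $S$ itself being $\ell=k$.

\begin{definition}
Let $\mathcal G$ be the undirected graph whose vertices are the cells of $\PP$ contained in $S$, with an edge between $C$ and $C'$ whenever $\overline{\pi(C)}\cap\pi(C')\ne\emptyset$.
\end{definition}

The sets $\pi(C)$ are connected, and so is $\pi(C)\cup\pi(C')$ for every edge. Thus the union of the $\pi(C)$ over one connected component of $\mathcal G$ is connected. Its closure does not meet the union belonging to any other component of $\mathcal G$. These unions are therefore the connected components of $\pi(S)$.

\begin{notation}
Let $\R_1$ be the real closure of $\R(\varepsilon_1)$, and $\R_2$ the real closure of $\R_1(\varepsilon_2)$, where $\varepsilon_1>0$ is infinitely small over $\R$ and $\varepsilon_2>0$ is infinitely small over $\R_1$. Let $\mathcal W\subset\R_2^{2k}$ be the set of $(x,x')\in\Ext(S)\times\Ext(S)$ such that $|\pi(x)-\pi(x')|\le\varepsilon_2$ and
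\begin{equation}
\label{eq:margin}
\varepsilon_1|x'|\le1,\qquad
P(x')=0\ \text{ or }\ |P(x')|\ge\varepsilon_1\quad\text{for every }P\in\PP .
\end{equation}
\end{notation}

\begin{lemma}
\label{lem:edges}
Let $C,C'$ be cells contained in $S$. Then $\overline{\pi(C)}$ meets $\pi(C')$ if and only if $\Ext(C)\times\Ext(C')$ meets $\mathcal W$.
\end{lemma}

\begin{proof}
Suppose that $x'\in C'$ and $\pi(x')\in\overline{\pi(C)}$. The point $x'$ has coordinates in $\R$, so it satisfies \eqref{eq:margin}. Extension commutes with closure and projection. Hence there is $x\in\Ext(C)$ with $|\pi(x)-\pi(x')|\le\varepsilon_2$, and $(x,x')\in\mathcal W$.

Now suppose that $\overline{\pi(C)}$ and $\pi(C')$ are disjoint. Work over $\R_1$, and let $K$ be the set of points of $\Ext(C')$ which satisfy \eqref{eq:margin}. If $\sigma$ is the sign condition of $C'$, the points of $\Ext(\Reali(\sigma))$ satisfying \eqref{eq:margin} form a closed and bounded set. Since $C'$ is closed in $\Reali(\sigma)$, the set $K$ is closed and bounded too, and so is $\pi(K)$. The latter is disjoint from the closed set $\Ext(\overline{\pi(C)})$. Their distance is thus a positive element of $\R_1$, and it exceeds $\varepsilon_2$. So $\Ext(C)\times\Ext(C')$ does not meet $\mathcal W$.
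\end{proof}

\begin{proof}[Proof of Theorem \ref{the:main}]
By (C), compute sample points for $\PP$, and keep those lying in $S$. Compare them pairwise by Proposition \ref{prop:cell}, and retain one in each cell. We now have the vertices of $\mathcal G$, each represented by a point of $\R^k$.

Next apply (C), over $\R_2$, to the $4s+2$ polynomials
\begin{gather*}
P(X),\quad P(X'),\quad P(X')\pm\varepsilon_1\qquad(P\in\PP),\\
1-\varepsilon_1^2|X'|^2,\qquad \varepsilon_2^2-|\pi(X)-\pi(X')|^2
\end{gather*}
in the $2k$ variables $X,X'$. Keep the sample points lying in $\mathcal W$. The cells of $\PP$ over $\R_2$ are the extensions of its cells over $\R$. So each cell of the new family lies in a single product $\Ext(C)\times\Ext(C')$. It is also either contained in $\mathcal W$ or disjoint from it. By Lemma \ref{lem:edges}, the products which contain one of the points we have kept give exactly the edges of $\mathcal G$.

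For each such point $(x,x')$, identify $C$ and $C'$ by comparing $x$ and $x'$ with the representatives of the vertices, using Proposition \ref{prop:cell} over $\R_2$. This yields the graph $\mathcal G$. Compute its connected components, and output the projection of one representative from each.

Given two points of $\pi(S)$, use (C) to find a point of $S$ above each of them, and locate their cells by Proposition \ref{prop:cell}. The given points lie in the same component of $\pi(S)$ if and only if these cells lie in the same component of $\mathcal G$.

In all, Proposition \ref{prop:cell} is called $(sd)^{O(k)}$ times. Each call involves only two points, so its input is defined over an extension generated by $\varepsilon_1,\varepsilon_2$ and at most two real roots of polynomials of degree $d^{O(k)}$. By Remark \ref{rem:extensions} the total cost is $(sd)^{O(k)}$.
\end{proof}

The dimension is read off from homology, by means of the following consequence of the existence of fundamental classes modulo $2$.

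\begin{lemma}
\label{lem:fundamental}
Let $\Omega$ be a non-empty union of connected components of a bounded real algebraic set $Z$. Then $\dim\Omega=\max\{i\mid b_i(\Omega)\ne0\}$.
\end{lemma}

\begin{proof}
Let $m=\dim\Omega$. The Zariski closure $Z'$ of $\Omega$ is contained in $Z$. It is a bounded algebraic set of dimension $m$, and $\Omega$ is open and closed in it. In a semi-algebraic triangulation of $Z'$, every $(m-1)$-simplex is a face of an even number of $m$-simplices \cite[Proposition 11.1.1]{BCR}. Hence the sum of the $m$-simplices contained in $\Omega$ is a non-zero cycle. There are no simplices of higher dimension, so $b_m(\Omega)\ne0$ and $b_i(\Omega)=0$ for $i>m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:main2}]
By (C), list the sign conditions $\sigma$ for which $\Reali(\sigma)$ is non-empty and contained in $S$. There are $(sd)^{O(k)}$ of them, and $\dim S$ is the largest of the numbers $\dim\Reali(\sigma)$. So it suffices to treat one such $\sigma$.

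Adjoin an infinitely large element $\omega$, and pass to the real closure. With Notation \ref{not:sigma}, let $Z$ be the zero set of
\[
Q_\sigma+\bigl(X_1^2+\cdots+X_{k+2}^2-\omega^2\bigr)^2 .
\]
It is bounded. Let $\Omega$ be the open and closed part of $Z$ on which $\sigma(P)P>0$ for all $P$ with $\sigma(P)\ne0$. The projection to the first $k$ coordinates has finite fibers on $\Omega$, and maps it onto
\[
\{x\in\Ext(\Reali(\sigma))\mid |x|^2+G_\sigma(x)^{-2}\le\omega^2\}.
\]
This set contains a neighborhood, in $\Ext(\Reali(\sigma))$, of every point of $\Reali(\sigma)$. Therefore $\dim\Omega=\dim\Reali(\sigma)$.

Proposition \ref{prop:algebraic}, applied with $k+2$ variables and degree $O(sd)$, computes the numbers $b_i(\Omega)$ at cost $(sd)^{O(k)}$. Lemma \ref{lem:fundamental} then gives the dimension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
A component of $S$ is a union of cells, so it is enough to define one cell $C$. Fix a point $a\in C$, and run the algorithm of Proposition \ref{prop:cell} on $a$ and a variable point $x$. It is a finite tree of sign tests which accepts exactly the points $x\in C$. By Definition \ref{def:cost}, each test is on a polynomial of degree $(sd)^{O(k)}$ in $x$. The disjunction over the accepting branches is the required formula.
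\end{proof}

\end{document}
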